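\documentclass{article}
\usepackage{a4wide}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{microtype}

\title{Multiplicative matchings in symmetric groups\\ and a barrier for fast matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\Ex}{\mathbb{E}}
\newcommand*{\Sym}{\mathfrak{S}}
\newcommand*{\Alt}{\mathfrak{A}}
\newcommand*{\D}{\mathcal{D}}
\newcommand*{\ts}{\mathsf{s}}
\newcommand*{\tab}{\mathsf{t}}
\newcommand*{\transp}{\mathsf{T}}
\newcommand*{\ip}[2]{\langle #1,#2\rangle}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\half}{\tfrac12}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

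\begin{document}
\maketitle

\begin{abstract}
We prove that multiplicative matchings in the symmetric group $\Sym_n$ have size $O(n!\,e^{-\kappa\sqrt n})$, for an absolute constant $\kappa>0$. As a consequence, the Cohn--Umans approach to matrix multiplication cannot prove $\omega=2$ by any simultaneous triple product property construction in symmetric or alternating groups.
\end{abstract}

\section*{Introduction}
A \emph{multiplicative matching} of size $m$ in a group $G$ is a list of $m$ triples $(x_i,y_i,z_i)\in G^3$ such that $x_iy_jz_k=1$ exactly when $i=j=k$. For odd primes $p$, progression-free sets in $\Z_p^n$ give examples. Gijswijt \cite{Gijswijt} and Ellenberg (see \cite{EG}) showed that such sets are exponentially small, building on the polynomial method of Croot, Lev and Pach \cite{CLP}. Their argument has two parts: a monomial that is split into factors has a factor of small degree, and monomials of small degree are rare. Here we apply this idea to the symmetric group $\Sym_n$.

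The motivation is the exponent $\omega$ of matrix multiplication. Triples $(A_i,B_i,C_i)$ of nonempty subsets of a finite group $G$ have the \emph{simultaneous triple product property} (STPP) if, for $(a,b)\in A_i\times B_i$, $(b',c)\in B_j\times C_j$ and $(c',a')\in C_k\times A_k$,
$$
(a^{-1}b)(b'^{-1}c)(c'^{-1}a')=1\quad\Longrightarrow\quad i=j=k,\ a=a',\ b=b',\ c=c'.
$$
By Cohn and Umans \cite{CU} for one triple, and Cohn, Kleinberg, Szegedy and Umans \cite{CKSU} in general, the inequality
\begin{equation}\label{CU}
\sum_i\bigl(|A_i||B_i||C_i|\bigr)^{s/3}\leq\sum_{\chi}\chi(1)^{s}
\end{equation}
then holds for $s=\omega$, where $\chi$ runs over the irreducible characters of $G$. One bounds $\omega$ by finding triples that violate (\ref{CU}) for $s$ close to $2$.

Symmetric groups have been candidates for this since \cite{CU}. The polynomial method excludes abelian groups of bounded exponent \cite{BCCGNSU}, powers of a fixed group \cite{Sawin} and many nilpotent groups \cite{BCCGU}. In $\Sym_n$, Blasiak, Church, Cohn, Grochow and Umans \cite{BCCGU} excluded triples of Young subgroups and left arbitrary subsets open. Blasiak, Cohn, Grochow, Pratt and Umans \cite{BCGPU} excluded single triples in groups of Lie type by means of quasirandomness \cite{Gowers}. For the alternating group $\Alt_n$ that argument saves only a power of $n$. Since $\Sym_n$ has $e^{\Theta(\sqrt n)}$ irreducible characters, a barrier requires a saving of $e^{-\Omega(\sqrt n)}$. We obtain this saving (Theorem \ref{main}) and deduce the barrier for all STPP constructions in $\Sym_n$ and $\Alt_n$ (Corollary \ref{barrier}). To our knowledge it was open even for a single triple.

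In place of the degree of a polynomial we use the Khovanov--Lauda--Rouquier grading on the group algebra of $\Sym_n$ in characteristic $2$, which was found by Brundan and Kleshchev \cite{BK1}. Most of the work goes into showing that this degree is concentrated near $n/2$. It is not a sum of independent terms, and we estimate it by writing it as a quadratic expression in free fermions.

\begin{remark}
The passage from a filtered group algebra to matchings (Proposition \ref{matching}) follows \cite{Petrov,BCCGU,SawinTao}. The passage from the STPP to matchings follows \cite{Strassen,BCCGNSU}. The fermionic description of the Plancherel measure is from \cite{Okounkov,PS}, and splitting operators into particle and hole parts is a standard device in mean-field theory, see e.g.\ \cite{BPS}. What is new is the concentration estimate, Lemma \ref{dimension}, and the use of the grading for this problem. We do not know whether $\sqrt n$ can be replaced by $n$ in Theorem \ref{main}.
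\end{remark}

\section*{Main theorem}
In what follows, $\F$ is an algebraically closed field of characteristic $2$, and $X\lesssim Y$ means $X\leq CY$ for an absolute constant $C$. We identify a partition $\lambda$ with its diagram. The box in row $i$ and column $j$ has \emph{content} $j-i$. For $c\in\Z$, put $\sigma_c(\lambda):=1$ if a box of content $c$ can be added to $\lambda$, put $\sigma_c(\lambda):=-1$ if one can be removed, and put $\sigma_c(\lambda):=0$ otherwise. A standard tableau $\tab$ of shape $\lambda$ is a chain $\emptyset=\lambda^0\subset\cdots\subset\lambda^n=\lambda$ in which one box is added at each step. There are $f_\lambda$ of these. If the $i$th box has content $c_i$, the \emph{degree} of $\tab$, as defined in \cite{BKW}, is
$$
\deg\tab:=\sum_{i=1}^n\ \sum_{\substack{c<c_i\\ c\equiv c_i\ (\mathrm{mod}\ 2)}}\sigma_c(\lambda^i).
$$
The following is all that we need from modular representation theory.

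\begin{theorem}[Brundan--Kleshchev \cite{BK1,BK2}; see also Hu--Mathas \cite{HM}]\label{grading}
The group algebra $\F\Sym_n$ has a decomposition $\bigoplus_{d\in\Z}R_d$ with $R_dR_{d'}\subseteq R_{d+d'}$, such that $\dim R_d$ is the number of pairs $(\ts,\tab)$ of standard tableaux with $n$ boxes, of the same shape, with $\deg\ts+\deg\tab=d$.
\end{theorem}

Let $g(\lambda)$ be the number of boxes of even content minus the number of boxes of odd content. Define
$$
w(\lambda):=\frac{|\lambda|+g(\lambda)}2-g(\lambda)^2,\qquad
D_c:=\frac14\sum_{c'\in\Z}\sgn(c-c')(-1)^{c+c'}\sigma_{c'},\qquad
\Delta(\tab):=\sum_{i=1}^nD_{c_i}(\lambda^i).
$$

\begin{lemma}\label{degree}
Adding a box of content $c$ does not change $D_c$. Moreover, $\sum_c(-1)^c\sigma_c=1-4g$, and $\deg\tab=\half w(\lambda)+\Delta(\tab)$ for every standard tableau $\tab$ of shape $\lambda$.
\end{lemma}
\begin{proof}
Adding a box of content $c$ lowers $\sigma_c$ by $2$, raises $\sigma_{c-1}$ and $\sigma_{c+1}$ by $1$, and leaves the other $\sigma_{c'}$ unchanged. This gives the first claim. By induction it also gives $\sum_{c\text{ even}}\sigma_c=1-2g$ and $\sum_{c\text{ odd}}\sigma_c=2g$, and hence the second claim.

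Suppose that a box of content $c$ is added to $\mu$. Let $d^-$ and $d^+$ be the sums of $\sigma_{c'}(\mu)$ over $c'\equiv c\pmod 2$ with $c'<c$ and $c'>c$, respectively. Then $d^-+d^+$ equals $-2g(\mu)$ for even $c$ and $2g(\mu)-1$ for odd $c$. In both cases this is the increase of $w$. Addable and removable boxes alternate, starting and ending with an addable one, so $\sum_{c'<c}\sigma_{c'}(\mu)=\sum_{c'>c}\sigma_{c'}(\mu)=0$. Therefore $d^--d^+=2D_c(\mu)$. The step contributes $d^-$ to the degree, and summing over the steps finishes the proof.
\end{proof}

We use the Bessel functions $J_r$, defined by $e^{ix\sin t}=\sum_{r\in\Z}J_r(x)e^{irt}$. They satisfy $\sum_rJ_r(x)^2=1$, $\sum_r|J_r(x)|<\infty$ and $|J_0(x)|\leq|x|^{-1/2}$. Graf's addition formula gives
\begin{equation}\label{graf}
\Bigl|\sum_{q\in\Z}J_q(x)J_{q+r}(x)e^{iq\xi}\Bigr|=\bigl|J_r\bigl(2x\sin(\xi/2)\bigr)\bigr|.
\end{equation}

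\begin{lemma}\label{bessel}
For $h\geq1$ and $x>0$ we have $\sum_{|r|\leq h}J_r(x)^2\lesssim(h/x)^{1/2}$.
\end{lemma}
\begin{proof}
The integral $h\int_{-1/h}^{1/h}(1-h|\xi|)e^{ir\xi}\,d\xi$ is nonnegative for every $r$, and at least $\half$ for $|r|\leq h$. Multiply it by $J_r(x)^2$ and sum over $r$. By (\ref{graf}), the result is at most $h\int_{-1/h}^{1/h}|2x\sin(\xi/2)|^{-1/2}d\xi\lesssim(h/x)^{1/2}$.
\end{proof}

Next we recall the fermionic Fock space, for which we refer to \cite{Okounkov,PS}. All Hilbert spaces are real. Let $\Z':=\Z+\half$, and let $(e_x)$ be the standard basis of $\ell^2(\Z')$. The Fock space has an orthonormal basis indexed by the subsets of $\Z'$ that differ from $\{x<0\}$ in finitely many points. We write $v_\lambda$ for the basis vector of $X(\lambda):=\{\lambda_i-i+\half: i\geq1\}$.

For $f\in\ell^2(\Z')$, the annihilation operator $\psi(f)$ and its adjoint $\psi^*(f)$ have norm $\|f\|$, and $\psi(f)\psi^*(f')+\psi^*(f')\psi(f)=\ip f{f'}$. Put $\psi_x:=\psi(e_x)$. To a trace class operator $Y$ on $\ell^2(\Z')$ one attaches a bounded operator $\Gamma(Y)$, by linearity and continuity from $\Gamma(ff'^\transp)=\psi^*(f)\psi(f')$. We have $\Gamma(Y)^*=\Gamma(Y^\transp)$ and $[\Gamma(Y),\Gamma(Y')]=\Gamma([Y,Y'])$. For each unit vector $\varphi$ there is a symmetric operator $0\leq\Pi_\varphi\leq1$ with
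$$
\ip\varphi{\Gamma(Y)\varphi}=\Tr(Y\Pi_\varphi).
$$
We denote the Hilbert--Schmidt norm by $\|\cdot\|_2$.

The operator $b_c:=\psi^*_{c+1/2}\psi_{c-1/2}$ adds a box of content $c$ if this is possible, and gives $0$ otherwise. Functions of partitions act diagonally on the $v_\lambda$. In particular, $\sigma_c=\psi^*_{c-1/2}\psi_{c-1/2}-\psi^*_{c+1/2}\psi_{c+1/2}$. Put
$$
F:=\sum_cb_c,\qquad L:=\sum_{x>0}x\,\psi_x^*\psi_x+\sum_{x<0}|x|\,\psi_x\psi_x^*,
$$
so that $Lv_\lambda=|\lambda|v_\lambda$.

Fix $\theta>0$. The vectors $u_k(x):=J_{x-k}(2\theta)$, for $k\in\Z'$, form an orthonormal basis of $\ell^2(\Z')$. We write $a_k:=\psi(u_k)$ and $Y_{jk}:=\ip{u_j}{Yu_k}$, and we let $\Pi$ be the projection onto the closed span of the $u_k$ with $k<0$. The relations $[F^*,F]=1$, $[L,F]=F$, $[F,\psi_x^*]=\psi_{x+1}^*$ and $[F^*,\psi_x^*]=\psi_{x-1}^*$ give the following standard identities for the orthogonal operator $U:=\exp(\theta(F-F^*))$:
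$$
U\psi_kU^*=a_k,\qquad ULU^*=L-\theta(F+F^*)+\theta^2,\qquad
\Omega:=Uv_\emptyset=e^{-\theta^2/2}\sum_\lambda\frac{\theta^{|\lambda|}f_\lambda}{|\lambda|!}\,v_\lambda.
$$
Thus $a_k\Omega=0$ for $k>0$, $a_k^*\Omega=0$ for $k<0$, and $\Pi_\Omega=\Pi$.

Let $\varphi$ be a unit vector that is a finite combination of the $v_\lambda$. Put $\nu_k:=\|a_k\varphi\|^2$ for $k>0$ and $\nu_k:=\|a_k^*\varphi\|^2$ for $k<0$. By the identities above, the \emph{energy} of $\varphi$ is
\begin{equation}\label{energy}
E:=\sum_k|k|\nu_k=\ip\varphi{L\varphi}-\theta\ip\varphi{(F+F^*)\varphi}+\theta^2.
\end{equation}
Since $0\leq\Pi_\varphi\leq1$, we have $\|(\Pi_\varphi-\Pi)u_k\|^2\leq\nu_k\leq1$ for all $k$. Splitting the sum at $|k|=\sqrt E$ gives
\begin{equation}\label{HS}
\|\Pi_\varphi-\Pi\|_2^2\leq\sum_k\nu_k\leq5\sqrt E.
\end{equation}

For a finite interval $I\subset\Z$, define
$$
K_I:=\sum_{c\in I}(-1)^c(b_c+b_c^*),\qquad N_I:=\sum_{c\in I}(-1)^c\sigma_c.
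$$
Then $K_I=\Gamma(\mathsf k_I)$ and $N_I=\Gamma(\mathsf n_I)$ for symmetric matrices $\mathsf k_I$ and $\mathsf n_I$ of operator norm at most $2$. Their rows and columns are supported on the set $\hat I:=\{c\pm\half: c\in I\}$. For $I=\{c\}$ we use the subscript $c$. Abbreviating $J_r(2\theta)$ to $J_r$, we find
$$
\Tr(\Pi\mathsf n_c)=(-1)^cJ_c^2,\qquad \Tr(\Pi\mathsf k_c)=2(-1)^c\sum_{r\geq c}J_rJ_{r+1}.
$$
As a function of $c$, the last sum is bounded by $1$ and has total variation at most $1$. Summation by parts shows that, for every $I$,
\begin{equation}\label{mean}
|\Tr(\Pi\mathsf n_I)|\lesssim1,\qquad|\Tr(\Pi\mathsf k_I)|\lesssim1.
\end{equation}

We will use these operators on the intervals of a random dyadic grid. Let $M\geq2$ be a power of $2$, assume that $\theta\leq M$, and put $\rho:=M/\theta$. Choose $y$ uniformly from the $M$ integers $-\frac32M+1,\ldots,-\frac12M$, and let $T:=\{y,\ldots,y+2M-1\}$. Then $T$ contains all $c$ with $|c|\leq M/2$, and $-T$ has the same distribution as $T$. For $\ell\in\{1,2,4,\ldots,M\}$, let $\D_\ell$ be the partition of $T$ into intervals of length $\ell$. Each interval of length $\ell$ belongs to $\D_\ell$ with probability at most $1/\ell$. Expectations $\Ex$ refer to $y$.

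\begin{lemma}\label{local}
Fix $\ell$, and let either $V_I=\mathsf k_I$ for all $I$, or $V_I=\mathsf n_I$ for all $I$. For each interval $I$ of length $\ell$ there is a trace class operator $V_I^\downarrow$, with $\|V_I^\downarrow\|_2^2\lesssim\ell$, such that $S_I:=\Gamma(V_I^\downarrow)-\Tr(\Pi V_I^\downarrow)$ satisfies
\begin{equation}\label{split}
\Gamma(V_I)=\Tr(\Pi V_I)+S_I+S_I^*,\qquad S_I\Omega=0.
\end{equation}
Moreover, for $\varphi$ and $E$ as above,
\begin{eqnarray}
\Ex\sum_{I\in\D_\ell}\|S_I\varphi\|^2&\lesssim&\rho^{1/2}(\ell/M)^{1/4}E,\label{small}\\
\Ex\sum_{I\in\D_\ell}\|\Gamma(V_I)\varphi\|^2&\lesssim&M+\rho^{1/2}E.\label{full}
\end{eqnarray}
\end{lemma}
\begin{proof}
Put $m:=\sqrt{\ell\theta}$. Let $Q_-$, $P$ and $Q_+$ be the projections onto the $u_k$ with $k<-m$, $|k|\leq m$ and $k>m$, respectively. Write $V=V_I$. Let $V^\circ$ be obtained from $PVP$, in the basis $(u_k)$, by keeping the entries with $j<k$, halving the diagonal and deleting the rest. Define
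$$
V^\downarrow:=V^\circ+(1-\half Q_+)VQ_++Q_-V(P+\half Q_-).
$$
Each entry $V^\downarrow_{jk}$ is $0$, $\half$ or $1$ times $V_{jk}$, and $V=V^\downarrow+(V^\downarrow)^\transp$. The entries $V_{jk}$ are absolutely summable, so $V^\downarrow$ is trace class. Also $\|V^\downarrow\|_2^2\leq\|V\|_2^2\lesssim\ell$. This proves the first identity in (\ref{split}).

The second and third terms of $V^\downarrow$ contribute to $S_I$ the operator
$$
S_I'=\sum_{x\in\hat I}\Bigl(\psi^*\bigl((1-\half Q_+)Ve_x\bigr)\,\psi(Q_+e_x)-\psi\bigl((P+\half Q_-)Ve_x\bigr)\,\psi^*(Q_-e_x)\Bigr).
$$
It annihilates $\Omega$. The left factors have norm at most $2$, we have $|\hat I|=\ell+1$, and each $x$ lies in $\hat I$ for at most two $I\in\D_\ell$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{high}
\sum_{I\in\D_\ell}\|S_I'\varphi\|^2\lesssim\ell\sum_{x\in\Z'}\bigl(\|\psi(Q_+e_x)\varphi\|^2+\|\psi^*(Q_-e_x)\varphi\|^2\bigr)=\ell\sum_{|k|>m}\nu_k\leq\frac{\ell E}m.
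\end{equation}

The remaining part is $S_I'':=\Gamma(V^\circ)-\Tr(\Pi V^\circ)$. It involves the products $a_j^*a_k$ with $j\leq k$. Group those with $k\geq|j|$ according to $k$. The others have $j<0$ and $|k|\leq|j|$. Rewrite these as $\delta_{jk}-a_ka_j^*$ and group them according to $j$. The constants cancel against $\Tr(\Pi V^\circ)$, and we obtain
$$
S_I''=\sum_{0<k\leq m}\psi^*(f_k)\,a_k-\sum_{-m\leq k<0}\psi(f_k)\,a_k^*,\qquad\text{where }\|f_k\|^2\leq\sum_{|j|\leq|k|}V_{jk}^2.
$$
Hence $S_I''\Omega=0$, which completes (\ref{split}). Furthermore,
\begin{equation}\label{low}
\|S_I''\varphi\|^2\leq\Bigl(\sum_{|k|\leq m}\|f_k\|\sqrt{\nu_k}\Bigr)^2\leq E\sum_{|k|\leq m}\frac1{|k|}\sum_{|j|\leq|k|}(V_I)_{jk}^2.
\end{equation}

To average (\ref{low}), put $q_{jk}(c):=(V_c)_{jk}$. This is $(-1)^c$ times a sum of two terms of the form $\pm J_{c-j\pm1/2}J_{c-k\pm1/2}$. By (\ref{graf}), applied at $\xi+\pi$, its Fourier transform satisfies
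$$
|\hat q_{jk}(\xi)|^2\lesssim\sum_{|r-(k-j)|\leq1}J_r\bigl(4\theta\cos(\xi/2)\bigr)^2\qquad(|\xi|<\pi).
$$
Lemma \ref{bessel} with $h=4|k|$ now gives $\sum_{|j|\leq|k|}|\hat q_{jk}(\xi)|^2\lesssim\bigl(|k|/(\theta\cos(\xi/2))\bigr)^{1/2}$. By Parseval's identity,
$$
\Ex\sum_{I\in\D_\ell}(V_I)_{jk}^2\leq\frac1\ell\sum_{c_0\in\Z}\Bigl(\sum_{c=c_0}^{c_0+\ell-1}q_{jk}(c)\Bigr)^2=\frac1{2\pi}\int_{-\pi}^\pi\Phi_\ell(\xi)\,|\hat q_{jk}(\xi)|^2\,d\xi,
$$
where $\Phi_\ell(\xi):=\sin^2(\ell\xi/2)/(\ell\sin^2(\xi/2))$ is the Fej\'er kernel. This kernel has integral $2\pi$ and is at most $2$ for $\pi/2\leq|\xi|\leq\pi$. Therefore $\int_{-\pi}^\pi\Phi_\ell(\xi)\cos(\xi/2)^{-1/2}d\xi\lesssim1$, and
$$
\Ex\sum_{I\in\D_\ell}\|S_I''\varphi\|^2\lesssim E\sum_{|k|\leq m}(|k|\theta)^{-1/2}\lesssim(m/\theta)^{1/2}E.
$$
Together with (\ref{high}), this bounds the left side of (\ref{small}) by a constant times $((\ell/\theta)^{1/2}+(\ell/\theta)^{1/4})E$. Since $\ell/\theta=\rho\ell/M$, with $\rho\geq1$ and $\ell\leq M$, inequality (\ref{small}) follows.

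Finally,
$$
\|S_I^*\varphi\|^2-\|S_I\varphi\|^2=\Tr\bigl([V^\downarrow,(V^\downarrow)^\transp]\Pi_\varphi\bigr)\leq2\|V^\downarrow\|_2^2\lesssim\ell.
$$
There are $2M/\ell$ intervals in $\D_\ell$, so (\ref{full}) follows from (\ref{mean}), (\ref{split}) and (\ref{small}).
\end{proof}

The exponential moments of $\Delta$ are governed by the operator $F_\tau:=\sum_cb_ce^{\tau D_c}$. Call a partition \emph{$M$-small} if it has at most $M/2$ rows and at most $M/2$ columns.

\begin{proposition}\label{form}
There are absolute constants $\eps_1\in(0,1]$ and $C_1\geq1$ with the following property. Let $M\geq2$ be a power of $2$, let $0<\theta\leq M$, and let $\eps:=|\tau|M\leq\eps_1$. Then every unit vector $\varphi$ in the span of the $v_\lambda$ with $\lambda$ $M$-small satisfies
$$
2\theta\ip\varphi{F_\tau\varphi}\leq\ip\varphi{L\varphi}+\theta^2+C_1(\eps^2+M^{-1/4})\theta.
$$
\end{proposition}
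\begin{proof}
For $|c|>M/2$, the operators $b_c$, $b_c^*$ and $\sigma_c$ annihilate $\varphi$. On $M$-small partitions we have $|\tau D_c|\leq1$, so $0\leq e^{\tau D_c}-1-\tau D_c\leq\tau^2D_c^2$. By Lemma \ref{degree}, $D_c$ commutes with $b_c+b_c^*$, which has norm $1$. It follows that, for every value of $y$,
\begin{equation}\label{taylor}
2\ip\varphi{F_\tau\varphi}\leq\ip\varphi{(F+F^*)\varphi}+\tau\ip\varphi{W\varphi}+\tau^2\sum_{|c|\leq M/2}\|D_c\varphi\|^2,
\end{equation}
where
$$
W:=\frac14\sum_{c,c'\in T}\sgn(c-c')K_cN_{c'}=\frac14\sum_\ell\sum_{I\in\D_\ell}\pm K_IN_{I'}.
$$
Here $I'$ denotes the sibling of $I$ in the dyadic subdivision of $T$, and the sign is $+$ when $I$ lies to the right of $I'$. The value $\ip\varphi{W\varphi}$ does not depend on $y$.

We first bound the last term of (\ref{taylor}). For $|c|\leq M/2$ we have $4(-1)^cD_c\varphi=\sum_\ell\pm N_{I'}\varphi$, where for each $\ell$ the interval $I\in\D_\ell$ is the one containing $c$. By Minkowski's inequality and (\ref{full}),
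\begin{equation}\label{second}
\sum_{|c|\leq M/2}\|D_c\varphi\|^2\leq\Bigl(\sum_\ell\Bigl(\ell\,\Ex\sum_{I\in\D_\ell}\|N_I\varphi\|^2\Bigr)^{1/2}\Bigr)^2\lesssim M(M+\rho^{1/2}E).
\end{equation}

Now consider the middle term. Transposing partitions fixes $\Omega$ and turns $K_c$ and $N_c$ into $K_{-c}$ and $N_{-c}$. Since $T$ and $-T$ have the same distribution, $\Ex\ip\Omega{W\Omega}=0$. Apply Lemma \ref{local} with $V_I=\mathsf k_I$. By (\ref{split}),
$$
K_IN_{I'}=S_I^*N_{I'}+N_{I'}S_I+\Gamma(Y_I),\qquad Y_I:=\Tr(\Pi\mathsf k_I)\,\mathsf n_{I'}+[\mathsf k_I^\downarrow,\mathsf n_{I'}].
$$
As $S_I\Omega=0$, this gives
$$
\ip\varphi{K_IN_{I'}\varphi}-\ip\Omega{K_IN_{I'}\Omega}=2\ip{S_I\varphi}{N_{I'}\varphi}+\Tr\bigl(Y_I(\Pi_\varphi-\Pi)\bigr).
$$
Each of the three matrices $\Tr(\Pi\mathsf k_I)\mathsf n_{I'}$, $\mathsf k_I^\downarrow\mathsf n_{I'}$ and $\mathsf n_{I'}\mathsf k_I^\downarrow$ has squared Hilbert--Schmidt norm $O(\ell)$. In the basis $(e_x)$, each has either its nonzero columns or its nonzero rows indexed by points of $\hat{I'}$, and no point lies in more than two of these sets. Hence $\|\sum_{I\in\D_\ell}\pm Y_I\|_2\lesssim\sqrt M$. We sum over $I$ and $\ell$ and average over $y$. Using the Cauchy--Schwarz inequality with (\ref{small}), (\ref{full}) and (\ref{HS}), we get
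\begin{eqnarray}
|\ip\varphi{W\varphi}|&\lesssim&\sum_\ell\Bigl(\rho^{1/4}(\ell/M)^{1/8}\sqrt E\,\bigl(M+\rho^{1/2}E\bigr)^{1/2}+\sqrt M\,E^{1/4}\Bigr)\nonumber\\
&\lesssim&\rho^{1/4}\sqrt{ME}+\rho^{1/2}E+\sqrt M\,E^{1/4}\log M.\label{first}
\end{eqnarray}

Multiply (\ref{taylor}) by $\theta$, and recall that $\theta|\tau|=\eps/\rho$, $M/\rho=\theta$, $\rho\geq1$ and $\eps\leq1$. By (\ref{second}) and (\ref{first}), the last two terms contribute at most a constant times
$$
\eps\sqrt{\theta E}+\eps E+\eps^2\theta+\theta^{3/4}E^{1/4}M^{-1/4}\log M.
$$
If $\eps_1$ is small enough, Young's inequality bounds this contribution by $E+C_1(\eps^2+M^{-1/4})\theta$. By (\ref{energy}), the first term contributes $\ip\varphi{L\varphi}+\theta^2-E$. Adding the two proves the proposition.
\end{proof}

We can now show that almost all of $\F\Sym_n$ has degree close to $n/2$. The squared coordinates of $\Omega$ define the Poissonized Plancherel measure on partitions. Under this measure, $X(\lambda)$ is a determinantal point process with the symmetric kernel $\Pi$ \cite{BOO}. Consequently, the number $Z$ of its points in a fixed set of $r$ sites is distributed as a sum of $r$ independent Bernoulli variables \cite{HKPV}. If $\mu$ is the mean of $Z$, Hoeffding's inequality \cite{Hoeffding} gives
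\begin{equation}\label{hoeffding}
\Pr(|Z-\mu|\geq t)\leq2e^{-2t^2/r}.
\end{equation}

\begin{lemma}\label{dimension}
There is an absolute constant $\kappa>0$ such that
$$
\sum_{|d-n/2|\geq n/6}\dim R_d\lesssim n!\,e^{-\kappa\sqrt n}.
$$
\end{lemma}
\begin{proof}
We may assume that $n$ is large. Let $M$ be the power of $2$ with $8\sqrt n\leq M<16\sqrt n$. Choose $(\ts,\tab)$ uniformly from the $n!$ pairs of standard tableaux with $n$ boxes and a common shape $\lambda$. By Lemma \ref{degree},
$$
\deg\ts+\deg\tab-n/2=\bigl(g(\lambda)/2-g(\lambda)^2\bigr)+\Delta(\ts)+\Delta(\tab).
$$
In view of Theorem \ref{grading}, it suffices to show that each of the following events has probability $e^{-\Omega(\sqrt n)}$:
\begin{enumerate}
\item[(i)] $\lambda$ is not $M$-small;
\item[(ii)] $\lambda$ is $M$-small and $|g(\lambda)/2-g(\lambda)^2|\geq n/12$;
\item[(iii)] $\lambda$ is $M$-small and $|\Delta(\ts)+\Delta(\tab)|\geq n/12$.
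\end{enumerate}
Put $r:=M/2$.

By the Robinson--Schensted correspondence, $\lambda_1$ is distributed as the length of the longest increasing subsequence of a random permutation. The number of rows has the same distribution. So (i) has probability at most $2\binom nr/r!\leq2(e^2n/r^2)^r\leq2^{1-r}$.

For (ii), take $\theta=\sqrt n$. The Poissonized Plancherel measure gives probability at least $1/(e\sqrt n)$ to $|\lambda|=n$, and conditioning on this yields our distribution of $\lambda$. So it suffices to bound the probability of (ii) under the Poissonized measure. Let $I:=\{-r,\ldots,r\}$. In the event (ii) we have $|g|\geq\sqrt n/4$, and hence $|N_I|=|1-4g|\geq\sqrt n-1$ by Lemma \ref{degree}. Let $Z_+$ and $Z_-$ count the points $x\in X(\lambda)$ with $|x|<r$ for which $x+\half$ is even and odd, respectively. Each counts points in a set of $r$ sites, and $N_I=2(Z_+-Z_-)+O(1)$ for all $\lambda$. The mean of $N_I$ is $O(1)$ by (\ref{mean}). Thus one of $Z_\pm$ deviates from its mean by at least $\sqrt n/5$. By (\ref{hoeffding}), this has probability at most $4e^{-2n/(25r)}$.

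For (iii), let $\tau=\pm\eps/M$ with $0<\eps\leq\eps_1$, and put $\eta:=C_1(\eps^2+M^{-1/4})$. Define
$$
\Psi(\theta):=\sum_{\lambda\ M\text{-small}}\frac{\theta^{|\lambda|}}{|\lambda|!}\Bigl(\sum_{\tab\text{ of shape }\lambda}e^{\tau\Delta(\tab)}\Bigr)v_\lambda,
$$
where $\lambda$ now runs over partitions of all sizes. Then $\theta\Psi'=L\Psi$, and $\Psi'$ is the orthogonal projection of $F_\tau\Psi$ onto the span of the $M$-small partitions. Writing $\beta:=\ip\Psi{F_\tau\Psi}/\|\Psi\|^2$, we therefore have
$$
\ip\Psi{L\Psi}=\theta\beta\|\Psi\|^2,\qquad\frac d{d\theta}\log\|\Psi\|^2=2\beta.
$$
For $0<\theta\leq\sqrt n$, Proposition \ref{form} applied to $\Psi/\|\Psi\|$ gives $2\theta\beta\leq\theta\beta+\theta^2+\eta\theta$, that is, $\beta\leq\theta+\eta$. Since $\Psi(0)=v_\emptyset$, integration yields $\|\Psi(\sqrt n)\|^2\leq e^{n+2\eta\sqrt n}$. Keeping only the terms with $|\lambda|=n$, we obtain
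$$
\frac1{n!}\sum_{\substack{|\lambda|=n\\ \lambda\ M\text{-small}}}\ \sum_{\ts,\tab\text{ of shape }\lambda}e^{\tau(\Delta(\ts)+\Delta(\tab))}\leq\frac{n!\,e^n}{n^n}\,e^{2\eta\sqrt n}\leq e\sqrt n\,e^{2\eta\sqrt n}.
$$
By Markov's inequality for both signs of $\tau$, the probability of (iii) is at most
$$
2e\sqrt n\,\exp\bigl((2\eta-\eps/192)\sqrt n\bigr).
$$
For $\eps:=\min(\eps_1,1/(800C_1))$ and $n$ large, this is $e^{-\Omega(\sqrt n)}$.
\end{proof}

For the application we need a slightly more general kind of matching, as in \cite{BCCGNSU}. A \emph{border matching} of size $m$ in $G$ consists of triples $(x_i,y_i,z_i)\in G^3$ and real numbers $\alpha_i,\beta_i,\gamma_i$, for $1\leq i\leq m$, such that
\begin{itemize}
\item $x_iy_iz_i=1$ and $\alpha_i+\beta_i+\gamma_i=0$ for all $i$;
\item $\alpha_i+\beta_j+\gamma_k>0$ whenever $x_iy_jz_k=1$ and $i,j,k$ are not all equal.
\end{itemize}
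A multiplicative matching is a border matching with all weights zero. In any border matching the $x_i$ are distinct, because $x_i=x_j$ with $i\neq j$ would give both $\alpha_i>\alpha_j$ and $\alpha_j>\alpha_i$. The same holds for the $y_i$ and for the $z_i$.

\begin{proposition}\label{matching}
For every real $a$, a border matching in $\Sym_n$ has size at most
$$
2\sum_{d<a}\dim R_d+\sum_{d\geq2a}\dim R_d.
$$
\end{proposition}
\begin{proof}
Let $\pi:\F\Sym_n\to\F$ be the coefficient of the identity. Put $H_1=H_2:=\bigoplus_{d\geq a}R_d$, and let $H_3$ be the space of all $h$ such that $\pi(R_dh)=0$ for every $d\geq2a$. Then $\pi(H_1H_2H_3)=0$, and the sum of the three codimensions is at most the stated bound. Suppose that a border matching has size $m$ greater than this sum.

We use three total orders on $\{1,\ldots,m\}$. The order $\prec_1$ sorts by increasing $\alpha_i$, with ties broken by increasing $i$. The order $\prec_2$ sorts by increasing $\beta_i$, with ties broken by decreasing $i$. The order $\prec_3$ sorts by increasing $\gamma_i$, with ties broken arbitrarily.

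The intersection of $H_1$ with the span of the $x_i$ has dimension at least $m-\codim H_1$. By Gaussian elimination, for all but at most $\codim H_1$ indices $i$, the space $H_1$ contains an element $h_1$ that equals $x_i$ plus a combination of the $x_j$ with $j\prec_1i$. The same holds for $H_2$ with the $y_i$ and $\prec_2$, and for $H_3$ with the $z_i$ and $\prec_3$. So some index $i$ admits all three elements $h_1,h_2,h_3$.

A term $x_jy_kz_l=1$ of the product $h_1h_2h_3$ has $j\preceq_1i$, $k\preceq_2i$ and $l\preceq_3i$. Hence $\alpha_j+\beta_k+\gamma_l\leq0$, which forces $j=k=l$. Then $\alpha_j=\alpha_i$ and $\beta_j=\beta_i$, and the tie-breaking rules give $j\leq i$ and $j\geq i$. It follows that $\pi(h_1h_2h_3)=1$, a contradiction.
\end{proof}

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $\kappa>0$ such that every border matching in $\Sym_n$, and in particular every multiplicative matching, has size $O(n!\,e^{-\kappa\sqrt n})$.
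\end{theorem}
\begin{proof}
Take $a=n/3$ in Proposition \ref{matching}. Every degree $d$ that occurs in the bound satisfies $|d-n/2|\geq n/6$, so Lemma \ref{dimension} applies.
\end{proof}

If $A\subseteq\Sym_n$ contains no solution of $xz=y^2$ other than those with $x=y=z$, then the triples $(x,x^{-2},x)$ with $x\in A$ form a multiplicative matching. So the same bound holds for $|A|$. We finish with the consequence for matrix multiplication.

\begin{corollary}\label{barrier}
There is an absolute constant $\eps_0>0$ such that (\ref{CU}) holds for all $s\in[2,2+\eps_0]$ and all STPP families in all of the groups $\Sym_n$ and $\Alt_n$. Hence no such family can be used in (\ref{CU}) to prove $\omega<2+\eps_0$.
\end{corollary}
\begin{proof}
Let $G$ be $\Sym_n$ or $\Alt_n$, and let $(A_i,B_i,C_i)$ be an STPP family in $G$. Let $m_i$ be the minimum and $p_i$ the sum of the three numbers $|A_i||B_i|$, $|B_i||C_i|$ and $|C_i||A_i|$. By the STPP, the elements $a^{-1}b$, taken over all $i$ and all $(a,b)\in A_i\times B_i$, are distinct. The same holds for the other two kinds of quotient. So each of the three products sums to at most $|G|$, and $\sum_ip_i\leq3|G|$.

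Number the elements of each of $A_i$, $B_i$ and $C_i$ consecutively from $1$, and write $\bar a$ for the number of $a$. There is an integer $h_i$ such that at least
$$
\frac{|A_i||B_i||C_i|}{|A_i|+|B_i|+|C_i|}\geq\frac{m_i}3
$$
triples $(a,b,c)\in A_i\times B_i\times C_i$ satisfy $\bar a+\bar b+\bar c=h_i$. To each of these, for every $i$, attach the triple $(a^{-1}b,\,b^{-1}c,\,c^{-1}a)$ and the weights
$$
\alpha=\bar a^2+2\bar a\bar b-2h_i\bar a+h_i^2,\qquad\beta=\bar b^2+2\bar b\bar c-2h_i\bar b,\qquad\gamma=\bar c^2+2\bar c\bar a-2h_i\bar c.
$$
By the STPP, a first, a second and a third entry with product $1$ come from the same $i$ and from pairs $(a,b)$, $(b,c)$ and $(c,a)$. Their total weight is $(\bar a+\bar b+\bar c-h_i)^2$. If this is zero, all three entries come from the single triple $(a,b,c)$. So we have a border matching, and Theorem \ref{main} gives $\sum_im_i\lesssim|G|e^{-\kappa\sqrt n}$. By H\"older's inequality,
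$$
\sum_i\bigl(|A_i||B_i||C_i|\bigr)^{2/3}\leq\sum_im_i^{1/3}p_i^{2/3}\lesssim|G|\,e^{-\kappa\sqrt n/3}.
$$
Consequently, for $n\geq n_0$ and all $s\geq2$, the left side of (\ref{CU}) is at most $|G|^{s/2}e^{-\kappa\sqrt n/4}$.

The number $k$ of irreducible characters of $G$ is at most twice the number of partitions of $n$, so $k\leq e^{4\sqrt n}$. As $\sum_\chi\chi(1)^2=|G|$, the right side of (\ref{CU}) is at least $k^{1-s/2}|G|^{s/2}$, by convexity. Hence (\ref{CU}) holds for $n\geq n_0$ and $2\leq s\leq2+\kappa/8$.

Only finitely many families remain. For the trivial group, (\ref{CU}) holds for every $s$. For $|G|>1$, by continuity it is enough to show that (\ref{CU}) is strict at $s=2$. We have
$$
\sum_i\bigl(|A_i||B_i||C_i|\bigr)^{2/3}\leq\sum_ip_i/3\leq|G|.
$$
Equality would force $|A_i|=|B_i|=|C_i|$ for all $i$ and $\sum_i|A_i|^2=|G|$. Then each of the three kinds of quotient would run over $G$ exactly once. Counting the solutions of $xyz=1$ with the STPP would give $|G|^2=\sum_i|A_i|^3\leq|G|^{3/2}$, which is false.
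\end{proof}

\end{document}
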